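# Area-enlargeability and the Rosenberg index below the maximal group C\*-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hanke and Schick proved that a closed area-enlargeable spin manifold has non-zero Rosenberg index in the K-theory of the maximal group C\*-algebra. We show that the index has infinite order already in a smaller completion, which equals the reduced one for large classes of groups. We then show that the reduced algebra itself does not suffice: in every dimension $n\ge4$ there is a closed area-enlargeable spin manifold whose reduced Rosenberg index vanishes. These manifolds are not enlargeable, which answers a question of Hanke and Schick.

## 1. Results

A closed oriented Riemannian $n$-manifold $M$ is *enlargeable* if, for every $\varepsilon>0$, some connected cover admits a map $f$ to $S^n$ that has non-zero degree, is constant outside a compact set, and satisfies $\|df\|\le\varepsilon$. It is *area-enlargeable* if the same holds with $\|\Lambda^2df\|\le\varepsilon$ [GL]. For spin $M$ with $\pi=\pi_1M$, write $\alpha_\mu(M)\in K_n(C^*_\mu\pi)$ for the Rosenberg index in a completion $C^*_\mu\pi$ of $\mathbb C\pi$.

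### Previous results

* Hanke and Schick [HS, Theorem 1.2] proved that area-enlargeability implies $\alpha_{\max}(M)\ne0$. Hanke [Han] extended this to infinite K-area, again for the maximal algebra.
* Hanke, Kotschick, Roe and Schick [HKRS] proved that enlargeability implies $\alpha_r(M)\neq0$ in the reduced algebra. Both the hypothesis and the conclusion are stronger than in [HS].
* Antonini, Buss, Engel and Siebenand [ABES] proved non-vanishing in the completion $C^*_\epsilon\pi$ given by the minimal exact correspondence crossed product. Their theorem concerns classes detected by products of cohomology classes of degree at most two.
* OpenAI [OAI] constructed a finitely generated group whose reduced assembly map is not rationally injective. Finite presentability is not asserted there, so that theorem provides no closed manifold with this fundamental group.

To my knowledge two questions have remained open. Does area-enlargeability imply $\alpha_r(M)\ne0$? Is every closed area-enlargeable manifold enlargeable ([HS, §1], [CS])?

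### New results

An *asymptotic representation* of $\pi$ is a sequence of maps $\sigma_i:\pi\to U(H_i)$, with $H_i$ Hilbert spaces, such that $\|\sigma_i(gh)-\sigma_i(g)\sigma_i(h)\|\to0$ for all $g,h$. Let $\lambda$ be the regular representation. Define $C^*_{\rm as}\pi$ as the completion of $\mathbb C\pi$ in the C\*-norm
$$\Big\|\sum a_gg\Big\|_{\rm as}=\sup_\sigma\ \limsup_i\Big\|\sum a_g\,\sigma_i(g)\otimes\lambda(g)\Big\|.$$

**Theorem A.** *If $M^n$ is a closed area-enlargeable spin manifold, then $\alpha_{\rm as}(M)$ has infinite order in $K_n(C^*_{\rm as}\pi)$. Moreover:*

1. *There are canonical surjections $C^*_{\max}\pi\to C^*_\epsilon\pi\to C^*_{\rm as}\pi\to C^*_r\pi$.*
2. *The norms $\|\cdot\|_{\rm as}$ and $\|\cdot\|_r$ agree on elements with non-negative coefficients. Hence $C^*_{\rm as}\pi\ne C^*_{\max}\pi$ whenever $\pi$ is not amenable.*
3. *$C^*_{\rm as}\pi=C^*_r\pi$ if $\pi$ is exact, or if $C^*_{\max}\pi$ has the local lifting property.*

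**Theorem B.** *For every $n\ge4$ there is a closed area-enlargeable spin $n$-manifold whose reduced Rosenberg index vanishes, in both complex and real K-theory. The area-contracting maps can be chosen with uniformly bounded Lipschitz constants.*

**Corollary C.**

1. *The Hanke–Schick theorem holds for the reduced algebra precisely in dimensions $n\le3$.*
2. *In every dimension $n\ge4$ some closed manifold is area-enlargeable but not enlargeable.*
3. *The stable Gromov–Lawson–Rosenberg conjecture [RS], formulated with the reduced algebra, is false.*
4. *There is a finitely presented group $\pi$ for which neither the reduced assembly map nor $K_*(C^*_\epsilon\pi)\to K_*(C^*_r\pi)$ is rationally injective.*

*Proof.* In dimensions at most three, fundamental groups are exact (by geometrization), so Theorem A applies. Now take $M$ from Theorem B. It gives the rest of (1), and it is not enlargeable by [HKRS]. Its products with Bott manifolds have non-zero maximal index, so they carry no metric of positive scalar curvature. This gives (3). Part (4) follows by comparing Theorems A and B. ∎

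### Methods and credit

Theorem A combines the bundles of [HS] with tensoring by the regular representation, as in [ABES].

Most of the paper proves Theorem B. Sections 3–7 share their architecture with [OAI]: an infinite cancellation of Bott classes, a voltage cover of a layered graph, and a decomposition of a Cayley graph into disjoint domains and a forest. They also build on ideas of [HLS] and [Osa]. We use no result of [OAI]. Its sharp alphabet estimate is replaced here by nearly orthogonal projections coming from finite subgroups, and the resulting group is recursively presented. Sections 8 and 9 produce a bounded winding cocycle, carry it through a Higman embedding, and turn it into area-contracting maps.

## 2. Proof of Theorem A

**The completion.** Fix $\sigma$, and put $P=\prod B(H_i)$ and $I=\bigoplus B(H_i)$. Then $\sigma$ is a homomorphism $\pi\to U(P/I)$.

Let $\mu$ be an exact correspondence crossed product. By [ABES, §2.1], the map $xg\mapsto x\sigma(g)g$ identifies the $\mu$-crossed product of $P/I$ for the action $\operatorname{Ad}\sigma$ with that for the trivial action. By exactness the latter is $(P\rtimes_\mu\pi)/(I\rtimes_\mu\pi)$, which maps to
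$$\prod\big(B(H_i)\otimes C^*_r\pi\big)\Big/\bigoplus\big(B(H_i)\otimes C^*_r\pi\big).$$
Composing with the map induced by $\mathbb C\to P/I$ gives $\|\cdot\|_{\rm as}\le\|\cdot\|_\mu$. Taking $\sigma$ trivial gives $\|\cdot\|_r\le\|\cdot\|_{\rm as}$. This proves (1). It also proves the exact case of (3), where we may take $\mu=r$.

Suppose $C^*_{\max}\pi$ has the local lifting property. On the operator system generated by the support of $a\in\mathbb C\pi$, lift $\sigma$ to unital completely positive maps into the $B(H_i)$. By the theorems of Arveson and Stinespring, these are compressions of representations of $\pi$. Fell absorption then gives $\|a\|_{\rm as}\le\|a\|_r$.

For (2), replace $\xi\in\ell^2(\pi;H_i)$ by its pointwise norm and use the triangle inequality. The second assertion of (2) is then Kesten's criterion.

**The index.** Restriction of asymptotic representations gives a homomorphism $C^*_{\rm as}\pi\otimes C^*\mathbb Z\to C^*_{\rm as}(\pi\times\mathbb Z)$. Replacing $M$ by $M\times S^1$ if necessary, we may therefore assume that $n$ is even.

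Proposition 1.5 of [HS], and the discussion following it, provide:

* split extensions $0\to\mathbb K\to C_i\to C_i'\to0$;
* Hilbert $C_i$-module bundles $F_i\to M$, with curvature tending to zero, such that $\operatorname{ind}D_{F_i}$ has a non-zero component $z_i\in K_0(\mathbb K)=\mathbb Z$;
* a $\prod C_i$-module bundle $V$ with components $F_i$, which is flat modulo $\bigoplus C_i$.

Let $\mathcal L$ be the reduced Mishchenko bundle, and put $B_i=C_i\otimes_{\min}C^*_r\pi$. Twisting by $V\otimes\mathcal L$ gives an index $x\in K_0(\prod B_i)$ with components $x_i=\operatorname{ind}D_{F_i\otimes\mathcal L}$.

Modulo $\bigoplus B_i$ this bundle is flat. Its holonomy is $g\mapsto[\sigma_i(g)\otimes\lambda(g)]$, where $\sigma_i(g)$ is parallel transport in $F_i$ along a fixed loop representing $g$. By definition the holonomy extends to $C^*_{\rm as}\pi$, and it sends $\alpha_{\rm as}(M)$ to the image of $x$. So if $k\alpha_{\rm as}(M)=0$, then $kx$ comes from $K_0(\bigoplus B_i)$, and $kx_i=0$ for almost all $i$.

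By split exactness, $[F_i]\in K^0(M;C_i)$ has a component $\xi_i\in K^0(M;\mathbb K)=K^0(M)$, and $\operatorname{ind}D_{\xi_i}=z_i$. The component of $x_i$ in $K_0(\mathbb K\otimes C^*_r\pi)$ is $\operatorname{ind}D_{\xi_i\otimes\mathcal L}$. Its trace is $z_i\ne0$ by Atiyah's $L^2$-index theorem. Hence $k=0$. ∎

## 3. Cancelling a Bott class

In Sections 3–8 the letter $n$ denotes a level, not a dimension.

Let $A=\bigoplus_{i\ge1}\mathbb Z/2$, with basis $a_1,a_2,\dots$. Put $A_n=\langle a_1,\dots,a_n\rangle$, and let $e_n\in\mathbb CA$ be the averaging projection of $A_n$. Thus $e_0=1$.

Let $F_\infty$ be free on $t_0,t_1,\dots$. Let $t_n$ act on $A$ by permuting $a_{n+1},a_{n+2},a_{n+1}a_{n+2}$ cyclically and fixing the other $a_i$. With $\mathbb Z^2=\langle u,v\rangle$ acting trivially, put
$$Q=\mathbb Z^2\times F_\infty,\qquad\Lambda=A\rtimes Q,\qquad u_n=u,\quad v_n=v,\quad w_n=u^{2^{n+1}-1}.$$
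The elements $t_n,u_n,v_n,w_n$ centralize $A_n$.

For a unitary representation $\mathcal H$ of $\Lambda$, define operators on $\mathcal H^\sharp=\bigoplus_{n\ge0}e_n\mathcal H$ by
$$(\mathbf s\eta)_n=\eta_{n+1},\qquad(\mathbf g\eta)_n=g_n\eta_n\quad(g=t,u,v,w).$$
Let $\beta=[u]\cdot[v]\in K_0(C^*\mathbb Z^2)$ be the Bott class.

**Lemma 3.1.** *There is $\varepsilon_0>0$ with the following property. Let $\Lambda\to G$ be a homomorphism that is injective on $\mathbb Z^2$, and let $\mathcal H=\ell^2G$ be the right regular representation. Let $U:\mathcal H^\sharp\to\mathcal H^k$ be an isometry that maps the zeroth summand identically to the first coordinate. Suppose $UxU^*$ is within $\varepsilon_0$ of $M_k(C^*_rG)$ for each $x\in\{1,\mathbf s,\mathbf t,\mathbf u,\mathbf v,\mathbf w\}$. Then $\beta$ maps to $0$ in $K_0(C^*_rG)$.*

*Proof.* Let $\mathcal B$ be the C\*-algebra generated by these six operators when $\mathcal H$ is the universal representation. It acts on $\mathcal H^\sharp$ for every $\mathcal H$.

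For a diagonal projection $P\in\mathcal B$ and $x\in\langle\mathbf u,\mathbf w\rangle$, let $\beta(x,P)\in K_0(\mathcal B)$ be the image of $\beta$ under $u\mapsto xP$, $v\mapsto\mathbf vP$. This is additive in $P$, and $\beta(xy,P)=\beta(x,P)+\beta(y,P)$.

The projection onto the zeroth summand is $\mathbf p=1-\mathbf s^*\mathbf s$. Put
$$f=1-\mathbf s\mathbf s^*=\operatorname{diag}(e_n-e_{n+1}),\qquad f'=\mathbf sf\mathbf s^*=\operatorname{diag}(e_{n+1}-e_{n+2}).$$
Since $\mathbf s$ commutes with $\mathbf u$ and $\mathbf v$, we have $\beta(\mathbf u,\mathbf p)=\beta(\mathbf u,f)$.

The element $t_n$ cyclically permutes the three non-trivial characters of $\langle a_{n+1},a_{n+2}\rangle$. Hence $f=\mathbf tf'\mathbf t^*+\mathbf t^*f'\mathbf t$. Also $\mathbf w^2\mathbf s=\mathbf s\mathbf w\mathbf u^{-1}$ and $w_0=u$. Therefore
$$\beta(\mathbf w,f)=2\beta(\mathbf w,f')=\beta(\mathbf w^2,f')=\beta(\mathbf w\mathbf u^{-1},f(1-\mathbf p))=\beta(\mathbf w\mathbf u^{-1},f).$$
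It follows that $\beta(\mathbf u,f)=0$, and so $\beta(\mathbf u,\mathbf p)=0$.

Write $\beta=[P_1]-[P_0]$. For some $r$ there is a partial isometry $z$ over $\mathcal B$ between $P_1\mathbf p\oplus1_r$ and $P_0\mathbf p\oplus1_r$. Fix a matrix of \*-polynomials in the generators within $1/8$ of $z$.

Now $UzU^*+\big(0\oplus(1-UU^*)1_r\big)$ is a partial isometry between two projections over $C^*_rG$ whose classes differ by the image of $\beta$. If $\varepsilon_0$ is small, depending only on the fixed polynomials, this partial isometry is within $1/4$ of a matrix over $C^*_rG$. Compress that matrix by the two projections and take its polar decomposition. This shows that the projections are equivalent over $C^*_rG$. ∎

## 4. A layered graph

Fix a prime $p\equiv1\pmod 4$, and put
$$d=p+1,\qquad\Delta=d+12,\qquad L(n)=\log_\Delta n.$$
Let $n_0$ be a power of $2$ that is large in terms of $p$. All estimates below are asserted for sufficiently large $n_0$. The symbol $o(1)$ denotes a quantity tending to $0$ as $n_0\to\infty$, uniformly in $n\ge n_0$.

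Let $p_n$ be the $n$-th prime congruent to $1$ modulo $4p$. By [LPS], the group $V_n=PSL_2(\mathbb F_{p_n})$ has a connected $d$-regular Cayley graph of girth at least $2\log_pp_n$, with no generator an involution. Its adjacency operator has norm at most $2\sqrt p$ on functions of mean zero. Put $N_n=|V_n|$. The prime number theorem for progressions gives $n^3\le N_n\le n^4$ and $N_{n+1}/N_n=1+o(1)$.

Start with the disjoint union of these graphs for $n\ge n_0$. Call their edges *expander edges*, and call $V_n$ *level $n$*. We add directed edges of six *kinds* $s,t,t',u,v,w$. Those of kind $s$ go from $V_n$ to $V_{n+1}$, and the others from $V_n$ to $V_n$.

Treat $n=n_0,n_0+1,\dots$ and the kinds in turn. Keep adding an edge $x\to y$ as long as there is a pair such that

* $x$ has no outgoing edge of this kind,
* $y$ has no incoming edge of this kind, and
* the current distance from $x$ to $y$ exceeds $L(n)$.

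Degrees never exceed $\Delta$, so a ball of radius $L(n)$ has at most $2n$ vertices. Thus at least $N_n-2n$ edges of each kind start in $V_n$. Call the resulting connected graph $\Theta$. It has the following property.

> **(Θ1)** A non-trivial reduced closed path that meets level $n$ has length greater than $L(n)/2$.

Indeed, such a path of length $\ell$ contains a cycle. By the girth bound, or by considering the last added edge of the cycle, it meets a level $n'$ with $\ell>L(n')$. Hence $n\le n'+\ell<\Delta^{2\ell}$.

Each oriented edge has one of $\Delta$ *directions*: a Cayley generator, a kind, or a reversed kind. At each vertex the outgoing directions are distinct.

**Lemma 4.1.** *There is a vertex colouring $c:\Theta^0\to J$, with $|J|\le n_0^5$, in which each vertex of $V_{n_0}$ has a colour of its own, and which satisfies:*

> **(Θ2)** *If two different reduced paths have the same sequences of colours and directions, and one of them meets level $n$, then their length is less than $L(n)/100$.*

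*Proof.* We adapt the method of [Osa]. Put $k(x)=\lfloor\log_2(\text{level of }x)\rfloor$. For $k\ge\log_2n_0-1$, let $\Theta_k$ be the subgraph induced on the vertices with $k(x)\in\{k,k+1\}$. It has at most $2^{5k+10}$ vertices. Put $\ell_k=\lfloor L(2^k)/100\rfloor$.

We inductively choose colourings $c_k$ of $\Theta_k$, with $J_0=J_0(\Delta)$ colours, having this property. If $j\le k$, and $\alpha\subset\Theta_j$ and $\alpha'\subset\Theta_k$ are reduced paths of length $\ell_j$ with the same directions, then $c_j(\alpha)\ne c_k(\alpha')$ unless $(j,\alpha)=(k,\alpha')$.

Choose $c_k$ uniformly at random. The paths in question are embedded, by (Θ1). If $j=k$, they differ at every position. So each violation of index $j$ has probability at most $J_0^{-(\ell_j+1)/2}$ and depends on at most $2(\ell_j+1)$ vertices. A given vertex is involved in at most
$$2(\ell_j+1)\Delta^{\ell_j}2^{5j+10}\le C^{\ell_j+1}$$
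violations of index $j$, where $C=C(\Delta)$.

By the Lovász local lemma, it suffices that $\sum_{E\ni x}2^{|E|}\Pr(E)\le1/2$ for each vertex $x$. Here $|E|$ is the number of vertices on which the violation $E$ depends. The sum is at most $\sum_{j\ge1}(4C/\sqrt{J_0})^{\ell_j+1}$. Since $\ell_j+1\ge jL(2)/100$, this is at most $1/2$ for large $J_0$.

Put $c(x)=(k\bmod3,\,c_{k-1}(x),\,c_k(x))$ with $k=k(x)$. Suppose that paths $(x_i)$ and $(x_i')$ violate (Θ2) at position $i_0$. The first coordinate of $c$ shows that $r=k(x_i')-k(x_i)$ is constant. We may assume $r\ge0$. Then $k=k(x_{i_0})\le\log_2n$, so the first path has a subpath of length $\ell_k$ through $x_{i_0}$.

That subpath lies in $\Theta_j$ for $j=k-1$ or $j=k$. The corresponding subpath of $(x_i')$ lies in $\Theta_{j+r}$, and the $c_j$-colours of the one equal the $c_{j+r}$-colours of the other. This contradicts the choice of the colourings.

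Finally, give the vertices of $V_{n_0}$ new distinct colours. This preserves (Θ2). ∎

Let $\Xi$ be the finite graph with one vertex for each colour, and one oriented edge for each triple (colour, direction, colour) that occurs in $\Theta$. The map $\Theta\to\Xi$ is a surjective immersion.

## 5. Small cancellation geometry

Put $t'_n=t_{n-n_0}$. Give an edge of kind $g\ne s$ at level $n$ the *voltage* $g_n\in Q$. Give $s$-edges and expander edges voltage $1$.

Let $Y\to\Theta$ be the associated $Q$-cover. Its vertex set is $Q\times\Theta^0$, and an edge $x\to y$ of voltage $g$ lifts to edges $(q,x)\to(qg,y)$. The edges of voltage $1$ connect $\Theta$, and the voltages generate $Q$. (This is the only purpose of the kind $t'$.) So $Y$ is connected.

Put $\Gamma=\pi_1\Xi/\langle\!\langle\pi_1Y\rangle\!\rangle$, and let $X\to\Xi$ be the corresponding $\Gamma$-cover. Edges of $X$ inherit directions from $\Xi$.

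By (Θ1) and (Θ2), the graph $Y$, labelled by the edges of $\Xi$, satisfies the graphical small cancellation condition $Gr'(1/50)$. The group it defines is the free product of $\Gamma$ and a free group. The Cayley graph of that group is a tree-like union of copies of $X$ joined at cut vertices. So two standard facts apply to $X$; see [GS, §2] and [LS, V.4].

> **(X1)** Every lift $Y\to X$ is an isometric embedding with convex image.
>
> **(X2)** (Greendlinger's lemma.) Every non-trivial cyclically reduced closed path in $X$ has a cyclic subpath $\sigma$ that is also a subpath of a cycle $r$ in a lift of $Y$, with $|\sigma|>\frac9{10}|r|$.

Fix one lift and regard $Y$ as a subgraph of $X$. The deck group $Q$ then becomes a subgroup of $\Gamma$. The translates $\gamma Y$, for $\gamma\in\Gamma/Q$, are called *sheets*. They cover $X$, and each has its own level function.

A reduced path lying in two different sheets is a *piece*. Its two projections to $\Theta$ are different, so (Θ2) bounds its length.

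A *small ball* in a sheet is a ball of radius $L(n)/20$ about a vertex of level $n$. It has at most $2n^{1/20}$ vertices. It contains every concatenation of at most four pieces in that sheet that starts at its centre. By (Θ1), it spans a tree and injects into $\Theta$, even if its radius is increased by one.

**Lemma 5.1.** *Three pairwise intersecting sheets have a common vertex. The intersection graph of the sheets has no induced cycle of length $4$ or $5$.*

*Proof.* Consider a geodesic polygon with at most five sides, lying in distinct sheets. We claim that it is null-homotopic in the graph $X$. If not, reduce it cyclically, which gives another such polygon. Take $\sigma$ and $r$ from (X2), lying in a sheet $C$.

The path $\sigma$ consists of at most six subpaths of sides. Those from sides assigned to sheets other than $C$ are pieces, and are shorter than $|r|/50$. If at most one comes from a side assigned to $C$, it has length at most $|r|/2$. If two do, then all other sides lie in $\sigma$, so this geodesic side is shorter than $4|r|/50$. Either way $|\sigma|<\frac9{10}|r|$, a contradiction.

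So the polygon lifts to a closed polygon in a tree. There, three sides have a common point, and among four or five sides two non-consecutive ones meet. ∎

**Lemma 5.2.** *Fix a vertex $o\in X$. One can assign to each sheet $C$ a height $h(C)\ge1$ and a small ball $B_C\subset C$ with the following properties, where $C^\circ$ denotes the set of vertices of $C$ outside $B_C$.*

1. *$h(C)=1$ if and only if $o\in C$, and then $B_C$ is centred at $o$. Heights of intersecting sheets differ by at most one.*
2. *If $C\ne D$ and $C$ meets $D^\circ$, then $h(C)=h(D)+1$, and $D$ is the only sheet of its height that meets $C$. In particular the sets $C^\circ$ are disjoint.*
3. *Call an edge internal if both its ends lie in the same $C^\circ$. The non-internal edges form a forest.*
4. *$H_1(X;\mathbb Z)=\bigoplus_CH_1(C;\mathbb Z)$.*

*Proof.* Let $\mathcal N$ be the flag complex of the intersection graph of the sheets together with the extra set $\{o\}$; compare [OP]. The sheets are connected and cover $X$, and $\pi_1X$ is generated by conjugates of loops in single sheets. Hence $\mathcal N$ is simply connected. The neighbours of $\{o\}$ form a clique, so by Lemma 5.1 there are no induced $4$- or $5$-cycles. Thus $\mathcal N$ is systolic.

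Let $h$ be the distance from $\{o\}$ in $\mathcal N$. We use two standard properties of systolic complexes [Che], [JS, §7]:

* (P1) Two neighbours of $C$ of height $h(C)-1$ are adjacent.
* (P2) Adjacent vertices $C,C'$ of equal height have a common neighbour of height one less.

These need no finiteness assumption. Join the two given vertices to $\{o\}$ by geodesics. Choose the geodesics, and a disc diagram filling the resulting loop, with as few triangles as possible. Interior vertices then lie in at least six triangles, and inner vertices of the geodesics in at least three. Gauss–Bonnet forces $C$, respectively both $C$ and $C'$, to lie in exactly one triangle.

Choose the centre $z_C$ of $B_C$ to be $o$ if $h(C)=1$. Otherwise choose it in $C\cap D$, for some sheet $D$ of height $h(C)-1$. This gives (1).

Call $x\in C$ *shared* if it lies in another sheet $C'$ with $h(C')\le h(C)$. We claim that $x$ is then joined to $z_C$ by at most three pieces in $C$. If $h(C)=1$, one piece suffices, by convexity. Otherwise some sheet $D'$ of height $h(C)-1$ meets both $C$ and $C'$: take $D'=C'$ or use (P2). By (P1), $D'$ meets $D$. Lemma 5.1 gives vertices in $C\cap D\cap D'$ and in $C\cap D'\cap C'$. Joining $z_C$ to $x$ through these two vertices proves the claim.

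For (2), let $x\in C\cap D^\circ$. Every vertex of $C\cap D$ is joined to $x$ by a piece. So none of them is a shared vertex of $D$, since otherwise $x\in B_D$. In particular $h(C)>h(D)$. If another sheet of height $h(D)$ met $C$, then (P1) and Lemma 5.1 would give a shared vertex of $D$ in $C\cap D$.

For (3), apply (X2) to a cycle of non-internal edges, obtaining $\sigma\subset r\subset C$. Every edge of $\sigma$ has an end in $B_C$. If $z_C$ has level $n$, this gives $|\sigma|\le L(n)/10+2$. But $|r|>L(n/2)/2$, a contradiction.

For (4), the groups $H_1(C)$ generate $H_1(X)$. Given a finite sum of non-zero $1$-cycles in distinct sheets, take a summand whose sheet $C$ has maximal height. It passes through a vertex of $C^\circ$, since $B_C$ spans a tree. By (2), no other summand passes through that vertex. So the sum is non-zero. ∎

## 6. The group

Put $m=\lceil\sqrt{n_0}\rceil$ and $K=(\mathbb Z/2)^m$.

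**Lemma 6.1.** *There are homomorphisms $\kappa_x:K\to A_n$, for $x\in V_n$ and $n\ge n_0$, with the following properties. For a vertex $y=(q,x)$ of $Y$ we write $\kappa_y=q\circ\kappa_x$.*

> **(K1)** *For each non-trivial character $\chi$ of $A_n$, at most $N_n/d$ vertices $x\in V_n$ have $\chi\circ\kappa_x=1$.*
>
> **(K2)** *For each small ball $B\subset Y$, the map $\bigoplus_{y\in B}K\to A$ given by the $\kappa_y$ is injective.*

*Proof.* Suppose the maps have been chosen below level $j$, and that (K2) holds for the part of every small ball below level $j$. Choose the maps at level $j$ independently and uniformly. Then (K1) fails with probability at most $2^j\,2^{N_j}\,2^{-mN_j/d}=o(1)$.

Up to the action of $Q$, at most $(2j)^5$ small balls meet level $j$. Each injects into $\Theta$ and involves at most $3mj^{1/20}\le j/2$ basis vectors. The image of each new basis vector is uniform in a $j$-dimensional subspace of $A$. It therefore lies in the span of the previous images with probability at most $2^{-j/2}$. So independence fails with probability at most $(2j)^5j2^{-j/2}=o(1)$. ∎

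Let $W$ be the group generated by copies $K_x=\{[x,k]:k\in K\}$ of $K$, for $x\in X^0$, and copies $\{[\gamma,a]:a\in A\}$ of $A$, for $\gamma\in\Gamma$, subject to
$$[\gamma q,a]=[\gamma,q(a)],\qquad[\gamma y,k]=[\gamma,\kappa_y(k)]\qquad(q\in Q,\ y\in Y^0).$$
The group $\Gamma$ acts on $W$ by translating the first entry. Put
$$G=W\rtimes\Gamma.$$
The inclusion $Q\le\Gamma$ and the map $a\mapsto[1,a]$ define a homomorphism $\Lambda\to G$ that is injective on $Q$.

**Lemma 6.2.** *Let $x_1,\dots,x_r$ be the ends of the edges that leave a vertex $o\in X$ in one given direction. Then $r\le|J|$, and $K_{x_1}*\dots*K_{x_r}\to W$ is injective.*

*Proof.* The $x_i$ have distinct colours, so $r\le|J|$. No sheet contains two of them. Indeed $X$ has no short cycles, by (X2), so by convexity such a sheet would contain two edges leaving $o$ in the same direction.

Apply Lemma 5.2 with base point $o$. Each $x_i$ lies in $B_C$ for a sheet $C$ of height one, and so lies in no set $D^\circ$.

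We construct a retraction of $W$ onto the free product. For this we need homomorphisms $\psi_x$ from $K$ to the free product such that, on each sheet $\gamma Y$, we have $\psi_{\gamma y}=\psi\circ\kappa_y$ for a single homomorphism $\psi$ defined on $A$.

Let $\psi_{x_i}$ be the inclusion of the $i$-th factor. Let $\psi_x$ be trivial for all other $x$ outside $\bigcup D^\circ$. We treat the sheets by induction on height, ensuring that the maps on any one sheet take values in a single factor.

When we reach a sheet $C$, the maps on $B_C$ are already defined, by Lemma 5.2(2). We check that they take values in a single factor. This is clear if $C$ meets no $D^\circ$ with $D\ne C$. Otherwise this $D$ is unique. If moreover $x_i\in C$, then $C$ meets a sheet of height one that contains $x_i$, and that sheet must be $D$. So all non-trivial maps on $B_C$ occur at vertices of $D$, and they take values in one factor.

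By (K2), these maps extend to a homomorphism $\psi$ from $A$ to that factor. Use $\psi$ to define the maps on $C^\circ$. ∎

## 7. The Bott class vanishes

**Proposition 7.1.** *If first $p$ and then $n_0$ are chosen large enough, then $\beta$ maps to $0$ in $K_0(C^*_rG)$.*

*Proof.* The group $G$ acts freely on $X^0\times W$ by $(w\gamma)(x,w')=(\gamma x,w\,\gamma(w'))$, with one orbit for each colour. So
$$\mathcal K=\bigoplus_{x\in X^0}\ell^2W\cong(\ell^2G)^{|J|}.$$
Let $e_x$ be the projection of $\ell^2W$ onto the right $K_x$-invariant functions. If $x$ and $y$ are adjacent, then $e_x$ and $e_y$ commute. For a set $Z$ of oriented edges, put
$$(T_Z\eta)(x)=\sum_{(x,y)\in Z}e_xe_y\,\eta(y).$$
Write $T_0$ for this operator when $Z$ consists of all oriented expander edges. Write $T_g$ when $Z$ consists of all edges of kind $g$. These operators are $G$-invariant and belong to $M_{|J|}(\mathbb CG)$.

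**Step 1: a norm bound.** Suppose the edges of $Z$ leave each vertex in at most $a$ directions, and enter each vertex in at most $b$ directions. We claim that
$$\|T_Z\|\le2\sqrt{ab}.\tag{7.1}$$

Take $x_1,\dots,x_r$ as in Lemma 6.2. For $i\ne j$, the norm of $e_{x_i}e_{x_j}$ is $|K|^{-1}$ times the norm of the adjacency operator of the Bass–Serre tree of $K*K$. This is at most $2|K|^{-1/2}$. Hence
$$\Big\|\sum_ie_{x_i}\Big\|=\big\|(e_{x_i}e_{x_j})_{i,j}\big\|\le1+2|J|\,2^{-m/2}\le2.$$
Now $T_Z=R_1^*R_2$, where $R_1,R_2:\mathcal K\to\bigoplus_Z\ell^2W$ are given by $(R_1\eta)(x,y)=e_y\eta(x)$ and $(R_2\eta)(x,y)=e_x\eta(y)$. We have $\|R_1\|^2\le2a$ and $\|R_2\|^2\le2b$, which proves (7.1).

**Step 2: the isometry.** Write $\mathcal H=\ell^2G=\bigoplus_\gamma\ell^2(W\gamma)$. Then
$$\mathcal H^\sharp=\bigoplus_{n\ge0}\bigoplus_{\gamma\in\Gamma}e_{\gamma,n}\,\ell^2W,$$
where $e_{\gamma,n}$ averages over $[\gamma,A_n]$ on the right. In these coordinates
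$$(\mathbf s\eta)_{\gamma,n}=\eta_{\gamma,n+1},\qquad(\mathbf g\eta)_{\gamma,n}=\eta_{\gamma g_n,n}.$$

Fix a decomposition as in Lemma 5.2. For $n\ge n_0$, define the *fibre* $F=F(\gamma,n)=\gamma(\{1\}\times V_n)$, and put $F^\circ=F\cap(\gamma Y)^\circ$. The sets $F^\circ$ are disjoint, and $|F\setminus F^\circ|\le3n^{1/20}\le N_n/d$.

Define an isometry $U_+$ from the part of $\mathcal H^\sharp$ with $n\ge n_0$ to $\mathcal K$ by
$$(U_+\eta)(x)=|F^\circ|^{-1/2}\eta_{\gamma,n}\qquad\text{for }x\in F^\circ,\ F=F(\gamma,n),$$
and by $0$ at all other vertices. Put $P=U_+U_+^*$.

**Step 3: $\|T_0/d-P\|\le7/\sqrt d$.** Orient each component of the forest of non-internal edges towards a root. By (7.1), applied to both orientations, the non-internal expander edges contribute at most $4\sqrt d$ to the norm of $T_0$.

The internal part of $T_0$ is a direct sum over the sets $F^\circ$. For $F=F(\gamma,n)$, decompose $\ell^2W$ under the characters $\chi$ of $A_n$, acting through $[\gamma,A_n]$. On the $\chi$-part, the operator is the adjacency matrix of the expander compressed to
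$$\{x\in F^\circ:\chi\circ\kappa_x=1\}.$$
The adjacency matrix divided by $d$ is within $2/\sqrt d$ of the projection onto the constants. For $\chi\ne1$, the compression of that projection has norm at most $1/d$, by (K1). For $\chi=1$, it is $|F^\circ|/N_n$ times the corresponding block of $P$. Adding the errors proves the estimate.

**Step 4: the other generators.** Let $g\in\{s,t,u,v,w\}$, and let $\mathbf g_+$ be the compression of $\mathbf g$ to the levels $n\ge n_0$. We claim that
$$\|U_+^*T_gU_+-\mathbf g_+\|=o(1).$$

The internal $g$-edges that start in $F(\gamma,n)^\circ$ all end in one fibre. It is $F(\gamma,n+1)$ if $g=s$, and $F(\gamma g_n,n)$ otherwise. There are $(1-o(1))N_n$ of these edges. So the internal edges contribute $\mathbf g_+$, with each block multiplied by a scalar $1-o(1)$.

A non-internal edge contributes only if it joins $C^\circ$ to $D^\circ$ with $C\ne D$. By Lemma 5.2(2), a sheet containing this edge must be $C$ or $D$. Hence one of its ends lies in
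$$S=\bigcup_C\{x\in C^\circ:x\text{ is adjacent to }B_C\}.$$
The set $S$ occupies a fraction $o(1)$ of each $F^\circ$, so $\|1_SU_+\|=o(1)$. By (7.1), these edges give an operator of the form $1_ST'+T''1_S$ with $\|T'\|,\|T''\|\le2$. This proves the claim.

By Steps 3 and 4, the operator $U_+\mathbf g_+U_+^*$ is within $O(d^{-1/2})+o(1)$ of $d^{-2}T_0T_gT_0$. The implied constant is absolute.

**Step 5: the low levels.** Let $U:\mathcal H^\sharp\to\mathcal H^{n_0}\oplus\mathcal K$ be the direct sum of $U_+$ and the inclusions $e_n\mathcal H\subset\mathcal H$ for $n<n_0$. On the low levels, the six operators of Lemma 3.1 are already matrices over $\mathbb CG$. It remains to treat the entry of $\mathbf s$ from level $n_0$ to level $n_0-1$.

The vertices of $V_{n_0}$ have distinct colours, so the fibres $F(\gamma,n_0)$ are disjoint. On level $n_0$, replace $F^\circ$ by $F$ in the definition of $U_+$. This changes the map by $o(1)$ and turns it into a column matrix over $\mathbb CG$. The adjoint of that column approximates the remaining entry.

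All errors are $O(d^{-1/2})+o(1)$. For suitable $p$ and $n_0$ they are less than $\varepsilon_0$, and Lemma 3.1 applies. ∎

Fix such $p$ and $n_0$ from now on.

## 8. Vortices and finite presentation

Write $[u,v]=uvu^{-1}v^{-1}$.

**Definition.** Let $\widehat G$ be a group with elements $u,v$, and put $G=\widehat G/\langle\!\langle[u,v]\rangle\!\rangle$. A *vortex* for $\widehat G$ consists of a transitive right $G$-set $\Omega$, a point $x_0\in\Omega$, and a function $b:\Omega\times\widehat G\to\mathbb Z$ such that:

* $b(x,gh)=b(x,g)+b(xg,h)$;
* $b(\cdot,g)$ is bounded for each $g$;
* $b(\cdot,[u,v])$ is the indicator function of $x_0$.

**Proposition 8.1.** *The group $G$ of Section 6 equals $\widehat G/\langle\!\langle[u,v]\rangle\!\rangle$ for a finitely generated, recursively presented group $\widehat G$ that has a vortex.*

*Proof.* **The presentation.** The group $\Gamma$ is the pushout of $\pi_1\Xi\leftarrow\pi_1\Theta\to Q$. The group $G$ is obtained from the free product of $\Gamma*_Q\Lambda$ and one copy $K^{(j)}$ of $K$ for each colour $j$, by imposing
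$$\gamma_x\,k^{(c(x))}\,\gamma_x^{-1}=\kappa_x(k)\qquad(x\in\Theta^0,\ k\in K).$$
Here $\gamma_x\in\pi_1\Xi$ is the image of a path of voltage-$1$ edges from the base vertex to $x$, closed up in a fixed spanning tree of $\Xi$.

Define $\widehat\Gamma$ and $\widehat G$ by the same presentations, with $Q$ replaced by $\widehat Q=F(u,v)\times F_\infty$. Then $G=\widehat G/\langle\!\langle[u,v]\rangle\!\rangle$. The map $\pi_1\Theta\to\widehat Q$ is onto, and the groups $\kappa_x(K)$ generate $A$ by (K1). So $\widehat G$ is finitely generated.

The graph $\Theta$, the colourings $c_k$ and the maps $\kappa_x$ were built by successive finite searches, each with a decidable condition and each guaranteed to succeed. Always taking the first admissible choice makes them computable. Thus $\widehat G$ is recursively presented.

**The vortex.** Repeat Section 5 with the voltage group $Q$ replaced by its quotient $\mathbb Z^2$. This gives $\bar Y\subset\bar X$ and $\bar\Gamma$. The results of that section still hold, since they use only (Θ1) and (Θ2).

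On the Cayley grid of $\mathbb Z^2$, let $b_0$ be the $1$-cochain that equals $1$ on the edges $u^k\to u^kv$ with $k\ge1$, and vanishes on all other edges. Its sum around the loop $[u,v]$ based at $q$ is $1$ if $q=1$, and $0$ otherwise.

Map $\bar Y$ to the grid by $(q,x)\mapsto q$, sending edges to straight paths. Each such path is constant, horizontal, or a single vertical edge. So the pull-back of $b_0$ is bounded by $1$.

By Lemma 5.2(4), there is a homomorphism $\omega:H_1(\bar X)\to\mathbb Z$ that is given by this pull-back on $\bar Y$ and vanishes on all other sheets. Every closed path $\alpha$ satisfies
$$|\omega(\alpha)|\le2|\alpha|.$$
This follows by induction from (X2). Replacing $\sigma$ by the rest of $r$ shortens $\alpha$ by more than $\frac45|r|$, and changes $\omega(\alpha)$ by at most $|r|$.

Represent $\omega$ by an integral cochain $b'$. Let $x_0\in\bar Y$ be the base vertex, and put
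$$\phi(x)=\min\{2|\alpha|-b'(\alpha):\alpha\text{ a path from }x_0\text{ to }x\}.$$
The minimum exists by the inequality above. The cochain $b=b'+\delta\phi$ is at most $2$ on every oriented edge, so $|b|\le2$.

Let $\Omega=\bar\Gamma x_0$, with $\pi_1\Xi$ acting by path lifting. Let $b(x,g)$ be the sum of $b$ along the lift of $g$ that starts at $x$. This is a cocycle, bounded in $x$ for each $g$.

Consider a loop in $\Theta$ whose $\widehat Q$-voltage is $1$ or $[u,v]$. Its lift at $\gamma x_0$ is a closed path in the sheet $\gamma\bar Y$. The value of $\omega$ on this path is $1$ if the voltage is $[u,v]$ and $\gamma=1$, and is $0$ otherwise. So the action descends to $\Gamma$, the cocycle descends to $\widehat\Gamma$, and $b(\cdot,[u,v])$ is the indicator of $x_0$. Pull these back along the map $\widehat G\to\widehat\Gamma$ that kills $A$ and the $K^{(j)}$. ∎

**Proposition 8.2.** *Let $\widehat G$ be any finitely generated, recursively presented group with a vortex. Then there is a finitely presented group $\widehat\pi\supset\widehat G$ with a vortex for the same $u,v$, such that $G$ embeds in $\pi=\widehat\pi/\langle\!\langle[u,v]\rangle\!\rangle$.*

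*Proof.* **The group.** We use Higman's rope trick [Hig]. Write $\widehat G=\Phi/N$, with $\Phi$ free of finite rank. The double $\Pi=\Phi*_N\Phi$ is finitely generated and recursively presented. By Olshanskii's theorem [Ols, Theorem 3], every such group embeds without distortion in a finitely presented group. Let $\Pi\le H$ be such an embedding.

Let $\varphi:\Pi\to\widehat G$ be the quotient map on the first factor and trivial on the second. Put
$$\widehat\pi=\big\langle H\times\widehat G,\ \tau\ \big|\ \tau^{-1}(l,1)\tau=(l,\varphi(l))\text{ for }l\in\Pi\big\rangle.$$

This group is finitely presented. Keep only the relations of $H$, the commutation relations between generators of $H$ and of $\Phi$, and the $\tau$-relations for the generators of $\Pi$. For $r\in N$, the two copies $r_1,r_2$ of $r$ are equal in $H$. Conjugating by $\tau$ gives $r_1r=r_2$, so the relation $r=1$ follows.

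The group $\pi$ is the corresponding HNN extension of $E=H\times G$. Its associated subgroups are $\Pi_1=\Pi\times1$ and the graph $\Pi_2$ of the map $\Pi\to G$. In particular $G\le\pi$.

**The set.** Put $S=H\times\operatorname{Stab}_G(x_0)$ and $\Omega'=S\backslash\pi$. The subgroup $S$ fixes a vertex of the Bass–Serre tree, so the quotient of that tree by $S$ is a rooted tree.

The vertices of this rooted tree are the $E$-orbits in $\Omega'$. The root is $\Omega$, with $H$ acting trivially. The edges are the $\Pi_1$-orbits $O$: such an edge joins the $E$-orbit containing $O$ to the one containing the $\Pi_2$-orbit $O\tau$.

Each non-root $E$-orbit is thus attached to its parent along a single $\Pi_i$-orbit. For a point $x$ of that $\Pi_i$-orbit we have
$$\operatorname{Stab}_E(x)\le\Pi_i,\tag{8.1}$$
because an element of $S$ that fixes a vertex also fixes the edge from that vertex towards the root.

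**The cocycle.** A cocycle for $\widehat\pi$ with $b(\cdot,\tau)=0$ is the same thing as a cocycle for $H\times\widehat G$ that satisfies
$$b(y,(l,1))=b(y\tau,(l,\varphi(l))).\tag{8.2}$$

On the root put $b(y,(h,g))=b(y,g)$. Since $\Pi$ is finitely generated and undistorted, there is an integer $C$ such that
$$|b(y,l)|\le C|l|_H\tag{8.3}$$
on the root, for both embeddings of $\Pi$. We extend $b$ outwards along the tree, keeping (8.3) with the same $C$.

Consider the next orbit $xE$, with $x$ as in (8.1), and identify $\Pi_i$ with $\Pi$. Condition (8.2) prescribes a $\Pi$-cocycle on $x\Pi$ that satisfies (8.3). The function $F(l)=b(x,l)$ is therefore $C$-Lipschitz for the left-invariant word metric $d_H$. It satisfies $F(l'l)=F(l')+F(l)$ whenever $l'\in\Pi$ fixes $x$.

The McShane extension
$$\widetilde F(h)=\min_{l\in\Pi}\big(F(l)+C\,d_H(l,h)\big)$$
is an integer-valued $C$-Lipschitz extension of $F$ to $H$. It satisfies $\widetilde F(l'h)=F(l')+\widetilde F(h)$ for the same $l'$. By (8.1), the formula
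$$b\big(x\cdot(h,g),\,(h',g')\big)=\widetilde F(hh')-\widetilde F(h)$$
is therefore well defined. It is a cocycle, it extends the prescribed one, and it is bounded by $C|h'|_H$. So (8.3) persists.

On non-root orbits the cocycle vanishes on $\widehat G$. Hence $b(\cdot,[u,v])$ is still the indicator of $x_0$. Finally, $b(\cdot,g)$ is bounded for each generator $g$ of $\widehat\pi$, and hence for every $g$. ∎

## 9. Proof of Theorem B

Apply Proposition 8.2 to the group of Proposition 8.1. We obtain a finitely presented group $\pi\supset G\supset\mathbb Z^2$. By Proposition 7.1 and the inclusion $C^*_rG\subset C^*_r\pi$, the class $\beta$ vanishes in $K_0(C^*_r\pi)$.

**The manifold.** Take a finite presentation complex of $\widehat\pi$ with $u,v$ among the generators, and attach one more cell along $[u,v]$. The result is a finite complex $Z$ with $\pi_1Z=\pi$, and it contains a torus $T^2$. Give $Z$ a piecewise Euclidean metric.

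Let $n\ge4$. Start with two copies of the inclusion $T^n\to Z\times T^{n-2}$, with the same spin structure. Perform spin surgeries over $Z\times T^{n-2}$ on finitely many $0$- and $1$-spheres. This gives a connected closed spin manifold $M$ with a Lipschitz map to $Z\times T^{n-2}$ that is an isomorphism on fundamental groups. The map is spin bordant to twice the inclusion of $T^n$.

**The index vanishes.** The index of $T^2$ in $K_0(C^*\mathbb Z^2)$ is $\pm\beta$. By the product formula, the index of $T^n$ maps to zero in $K_n(C^*_r(\pi\times\mathbb Z^{n-2}))$. The image of its real index is then annihilated by $2$, because complexification followed by realification is multiplication by $2$. By bordism invariance, both the complex and the real reduced index of $M$ vanish.

**The manifold is area-enlargeable.** The last step follows the codimension-two idea of [GL, §7]. Let $\bar Z\to Z$ be the connected cover whose fibre is the set $\Omega'$ of the vortex. The vortex gives a bounded integral $1$-cochain $b$ on $\bar Z$. Its coboundary is the indicator of a single $2$-cell, which lies over the cell of $T^2$. Let $D$ be a small open disc in that cell.

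Define $\theta:\bar Z\setminus D\to\mathbb R/\mathbb Z$ by wrapping each edge $e$ exactly $b(e)$ times and extending over the $2$-cells. Only finitely many boundary patterns occur, so $\theta$ can be chosen locally Lipschitz with a uniform constant. It has degree $\pm1$ on $\partial D$. Put $\rho=\operatorname{dist}(\cdot,D)$, a proper $1$-Lipschitz function on $\bar Z$.

Fix two smooth maps of degree one:

* $\Psi_1:\mathbb R/\mathbb Z\times\mathbb R\to S^2$, which sends $(\theta,t)$ to the north pole for $t\le1/3$ and to the south pole for $t\ge2/3$;
* $\Psi_2:S^2\times T^{n-2}\to S^n$, which is constant on $\{\text{south pole}\}\times T^{n-2}$.

For a positive integer $R$, define
$$f_R:\bar Z\times(\mathbb R/R\mathbb Z)^{n-2}\to S^n,\qquad f_R(x,y)=\Psi_2\Big(\Psi_1\big(\theta(x),\rho(x)/R\big),\,y/R\Big).$$
This makes sense over $D$, since there $\Psi_1$ does not depend on $\theta$. The map $f_R$ is constant outside a compact set.

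By Stokes' theorem, the degree of $\Psi_1(\theta,\rho/R)$ on the full preimage of $T^2$ equals, up to sign, the degree of $\theta$ on $\partial D$. So $f_R$ has degree $\pm1$ on the full preimage of $T^n$. Its pull-back to the induced connected cover $M_R\to M$ therefore has degree $\pm2$.

On $M_R$, replace the pulled-back maps $\theta$, $\rho$ and $y$ by close smooth approximations whose derivatives are bounded independently of $R$. Then $df_R$ is the sum of two terms. One is a map of rank at most one and bounded norm, coming from $d\theta$. The other has norm $O(1/R)$. Hence
$$\|df_R\|=O(1),\qquad\|\Lambda^2df_R\|=O(1/R).$$
Letting $R\to\infty$ shows that $M$ is area-enlargeable. ∎

## References

* [ABES] P. Antonini, A. Buss, A. Engel, T. Siebenand, *Strong Novikov conjecture for low degree cohomology and exotic group C\*-algebras*, arXiv:1905.07730v3.
* [Che] V. Chepoi, *Graphs of some CAT(0) complexes*, Adv. Appl. Math. 24 (2000).
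* [CS] S. Cecchini, T. Schick, *Enlargeable metrics on nonspin manifolds*, arXiv:1810.02116.
* [GL] M. Gromov, H. B. Lawson, *Positive scalar curvature and the Dirac operator on complete Riemannian manifolds*, Publ. Math. IHÉS 58 (1983).
* [GS] D. Gruber, A. Sisto, *Infinitely presented graphical small cancellation groups are acylindrically hyperbolic*, arXiv:1408.4488.
* [Han] B. Hanke, *Positive scalar curvature, K-area and essentialness*, arXiv:1011.3987.
* [Hig] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London A 262 (1961).
* [HKRS] B. Hanke, D. Kotschick, J. Roe, T. Schick, *Coarse topology, enlargeability, and essentialness*, Ann. Sci. ENS 41 (2008); arXiv:0707.1999.
* [HLS] N. Higson, V. Lafforgue, G. Skandalis, *Counterexamples to the Baum–Connes conjecture*, GAFA 12 (2002).
* [HS] B. Hanke, T. Schick, *Enlargeability and index theory: infinite covers*, K-Theory 38 (2007); arXiv:math/0604540.
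* [JS] T. Januszkiewicz, J. Świątkowski, *Simplicial nonpositive curvature*, Publ. Math. IHÉS 104 (2006).
* [LPS] A. Lubotzky, R. Phillips, P. Sarnak, *Ramanujan graphs*, Combinatorica 8 (1988).
* [LS] R. Lyndon, P. Schupp, *Combinatorial Group Theory*, Springer, 1977.
* [OAI] OpenAI, *A torsion-free counterexample to reduced Baum–Connes injectivity*, preprint, 23 September 2026, github.com/openai/math.
* [Ols] A. Yu. Olshanskii, *On subgroup distortion in finitely presented groups*, Sb. Math. 188 (1997).
* [OP] D. Osajda, T. Prytuła, *Classifying spaces for families of subgroups for systolic groups*, Groups Geom. Dyn. 12 (2018).
* [Osa] D. Osajda, *Small cancellation labellings of some infinite graphs and applications*, Acta Math. 225 (2020).
* [RS] J. Rosenberg, S. Stolz, *A "stable" version of the Gromov–Lawson conjecture*, Contemp. Math. 181 (1995).
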